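\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\def\geq{\geqslant}
\def\leq{\leqslant}
\def\cong{\simeq}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\Aff{{\mathbb A}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
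\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title[Rationality of the moduli space of Prym curves of genus eight]
{On the rationality of the moduli space of Prym curves of genus eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space $\cR_8$ of Prym curves of genus $8$ is rational. To this end we show that it is birational to the moduli space of triples formed by an elliptic curve, a stable vector bundle of rank $2$ and degree $7$ on it, and a skew form, up to scalars, on the sections of this bundle.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{Prym curve} of genus $g$ is a pair $(C,\eta)$, where $C$ is a smooth irreducible complex projective curve of genus $g$ and $\eta$ is a line bundle of order two on $C$. For $g\geq 2$ such pairs have an irreducible moduli space $\cR_g$ of dimension $3g-3$, which is a finite cover of $\cM_g$. When $\omega_C\otimes\eta$ is very ample, the image of $C$ in $\PP^{g-2}$ is called a \emph{Prym--canonical curve}.

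The space $\cR_g$ is rational for $g\leq 4$ \cite{Ca,Dol} and unirational for $5\leq g\leq 7$ \cite{ILS,Don,Ve,FV1}, while it is of general type for large $g$ \cite{FL}. Farkas and Verra proved that $\cR_8$ and $\cR_9$ are uniruled \cite{FV1,FV2}. Some special loci can be parametrized in every genus: for instance, Ciliberto, Dedieu, Galati and Knutsen \cite{CDGK} showed the unirationality of the locus where $|\omega_C\otimes \eta|$ has no base points and is not very ample. In this paper we are concerned with the whole of $\cR_8$, and we prove:

\begin{thm}\label{thm:main}
The moduli space $\cR_8$ is rational.
\end{thm}

To the best of our knowledge, the corresponding statement for $\cM_8$, of which $\cR_8$ is a cover of degree $2^{16}-1$, is not known; the stable rationality of $\cM_8$ is proved in the recent preprint \cite{SR}.

Theorem \ref{thm:main} rests on a normal form for the general Prym curve of genus $8$. Let $E$ be a smooth curve of genus one and $\cF$ a stable vector bundle of rank $2$ and degree $7$ on $E$. The spaces $F=H^0(\cF)$ and $V=H^0(\det\cF)$ have dimension $7$, and $E$ is embedded in $\PP^6=\PP(V^*)$. Each $v\in V^*$ defines a skew form $\Phi_v\in\wedge^2F^*$, given by $\Phi_v(f,f')=v(f\wedge f')$.

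\begin{thm}\label{thm:model}
For a general $\beta\in\wedge^2F^*$, the locus
\begin{equation}\label{eq:locus}
\bigl\{[v]\in\PP^6 \;\big|\; \Phi_v\wedge\Phi_v\wedge\beta \text{ is a multiple of } \beta\wedge\beta\wedge\beta\bigr\}
\end{equation}
is the union of a point, of the curve $E$, and of a Prym--canonical curve of genus $8$. This defines a birational map from the moduli space $\cT$ of triples $(E,\cF,[\beta])$, with $[\beta]\in\PP(\wedge^2F^*)$, to $\cR_8$.
\end{thm}

We also obtain:

\begin{corollary}\label{cor:more}
The locus of Prym varieties in the moduli space $\cA_7$ of principally polarized abelian sevenfolds is rational, and so is the moduli space $\cR_{8,1}$ of Prym curves of genus $8$ with a marked point.
\end{corollary}

The link between elliptic septics and curves of genus $8$ comes from the study of syzygies. Chiodo, Eisenbud, Farkas and Schreyer \cite[\S 5]{CEFS} found that the curves of genus $8$ and degree $14$ in $\PP^6$ whose quadrics have a linear syzygy of rank $6$ are residual to elliptic normal curves in certain half--canonical curves of degree $21$ (for which see also \cite{ELMS}). They deduced that these curves form a unirational divisor in the universal Picard variety, and their computations indicated that this divisor contains $\cR_8$, so that the Prym--Green conjecture fails in genus $8$. This was then proved by Colombo, Farkas, Verra and Voisin \cite{CFVV}. Now $\cR_8$ has codimension $7$ in that divisor, and the new point in Theorem \ref{thm:model} is that it singles out the syzygies which produce points of order two. They are the ones built from the Pl\"ucker quadrics $\Phi_v\wedge\Phi_v$ as in \eqref{eq:locus}, and for given $E$ and $\ker\beta$ they form a linear space. Our proof does not use the results of \cite{CEFS,CFVV}, nor any machine computation.

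Section \ref{sec:prel} collects the tools we need. In \S\ref{sec:constr} we construct the Prym curve attached to $(E,\cF,[\beta])$, and in \S\ref{sec:bir} we recover the triple from the curve, which proves Theorem \ref{thm:model}. Theorem \ref{thm:main} is proved in \S\ref{sec:rat}, by placing $E$ on the quintic del Pezzo threefold. The last section contains the proof of Corollary \ref{cor:more} and some remarks.

\section{Preliminary results}\label{sec:prel}

We work over $\CC$. Projective spaces and Grassmannians parametrize subspaces, powers of skew forms are exterior powers, and $\approx$ denotes birational equivalence.

\subsection{Skew forms attached to an elliptic curve}\label{ssec:klein}

Let $E$ be a smooth curve of genus one and $M$ a line bundle of odd degree $n=2h+1\geq5$ on it. By \cite{At} there is, up to isomorphism, a unique indecomposable bundle $\cF$ of rank $2$ with determinant $M$, and it is stable. It is globally generated and $F=H^0(\cF)$ has dimension $n$. We set $V=H^0(M)$, embed $E$ in $\PP(V^*)$, and define $\Phi_v\in\wedge^2F^*$ for $v\in V^*$ as in the introduction. This is the classical Klein matrix of $E$, and the next lemma is known (cf.\ \cite{BH,Fi}). We give the short proof, since we need the description of the kernels.

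\begin{lemma}\label{lem:klein}
Let $v\in V^*$ be non--zero. Then either $\Phi_v$ has rank $2h$, or there is an effective divisor $\Delta$ on $E$, with $1\leq\deg\Delta<h$, such that $[v]$ lies in the span of $\Delta$ and
\[
\ker\Phi_v=H^0(\cF(-\Delta)),\qquad \rk\Phi_v=2\deg\Delta .
\]
In particular $v\mapsto\Phi_v$ is injective, and $\Phi_v$ has rank $2$ if and only if $[v]\in E$.
\end{lemma}

\begin{proof}
By Serre duality $v$ defines a non--split extension $0\to\cO_E\to\cP\to M\to0$. We have $\Hom(\cF,\cO_E)=0$, $\Hom(\cF,M)=F$ and $\Ext^1(\cF,\cO_E)=F^*$, and the coboundary map $F\to F^*$ is $\pm\Phi_v$. Hence $\ker\Phi_v=\Hom(\cF,\cP)$.

If $\cP$ is indecomposable, then $\cP\cong\cF$ and the kernel has dimension $1$. Otherwise $\cP=N\oplus N'$ with $\deg N\leq h<\deg N'$. The given section of $\cP$ vanishes nowhere, so its component in $N$ is non--zero. Let $\Delta$ be the divisor of this component. Then $\Delta\neq0$, since the extension does not split. The composition $N'\to\cP\to M$ identifies $N'$ with $M(-\Delta)$, so $v$ vanishes on $H^0(M(-\Delta))$. By stability $\Hom(\cF,N)=0$, whence $\ker\Phi_v=\Hom(\cF,M(-\Delta))=H^0(\cF(-\Delta))$, which has dimension $n-2\deg\Delta$.

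Finally, for $x\in E$ we have $\Phi_x(f,f')=f(x)\wedge f'(x)$, which has rank $2$.
\end{proof}

\subsection{The Huneke--Ulrich ideal}\label{ssec:hu}

We will use the following:

\begin{thm}[\cite{HU}, see also \cite{Ku}]\label{thm:hu}
Let $A$ be a skew $6\times6$ matrix and $\ell$ a vector of length $6$, whose $15+6$ entries are indeterminates. In the polynomial ring on these indeterminates, the entries of $A\ell$ and the Pfaffian $\Pf(A)$ generate an ideal of height $5$ whose quotient ring is Gorenstein, in particular Cohen--Macaulay.
\end{thm}

Let $X\subset\PP^{20}$ be the scheme defined by this ideal. Its intersection with $\{\ell=0\}$ has dimension $13$. On the open set $\{\ell\neq0\}$ the equation $\Pf(A)=0$ is redundant, as one sees by multiplying $A\ell$ by the Pfaffian adjoint of $A$. On this open set $X$ is therefore the zero scheme of the section $A\ell$ of $\cN(2)$, where
\begin{equation}\label{eq:N}
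\cN=\ker\bigl(\ell:\cO^{\oplus6}\to\cO(1)\bigr)
\end{equation}
has rank $5$ and determinant $\cO(-1)$. Moreover $X$ is smooth there, because for fixed $\ell\neq0$ the linear map $A\mapsto A\ell$ is onto the fibre of $\cN$.

\subsection{Rational quotients}\label{ssec:quot}

If a linear algebraic group $G$ acts on an irreducible variety $S$, we denote by $S/G$ any variety with function field $\CC(S)^G$. By Rosenlicht's theorem, $S\dashrightarrow S/G$ is, up to birational equivalence, the only dominant $G$--invariant rational map that separates general orbits. The action is \emph{generically free} if the general point has trivial stabilizer. We will repeatedly use the no--name lemma:

\begin{lemma}[cf.\ \cite{BK}, {\cite[\S4]{CGR}}]\label{lem:noname}
Let $G$ act generically freely on $S$, and let $\cV$ be a $G$--linearized vector bundle of rank $r$ on $S$. Then $\cV$ has a basis of invariant sections over a dense invariant open subset of $S$. In particular
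\[
\cV/G\approx S/G\times\Aff^r\quad\text{and}\quad \Gr(k,\cV)/G\approx S/G\times\Gr(k,r).
\]
\end{lemma}

Fix now a vector space $F$ of dimension $7$. Let $\cH$ be the open subset of the Hilbert scheme of $\Gr(2,F^*)$ parametrizing smooth connected curves $E$ of genus one and degree $7$ on which the dual tautological bundle restricts to a stable bundle $\cF$, with $F\to H^0(\cF)$ bijective. The orbits of $\PGL(F)$ in $\cH$ correspond to isomorphism classes of pairs $(E,\cF)$. Any two line bundles of degree $7$ on $E$ differ by a translation, so every such pair is isomorphic to $(E,\cF_1(3o))$, where $o\in E$ and $\cF_1$ is the non--split extension of $\cO_E(o)$ by $\cO_E$. Hence $\cH$ is irreducible, and its orbits are classified by the $j$--invariant. Since $\cF$ is simple, the stabilizer of $E$ embeds in the group of automorphisms of $E$ preserving $\det\cF$, which is finite.

The moduli space in Theorem \ref{thm:model} and two auxiliary ones are defined as
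\begin{gather*}
\cT=\bigl(\cH\times\PP(\wedge^2F^*)\bigr)/\PGL(F),\\
\cB=\bigl(\cH\times\PP(F)\bigr)/\PGL(F),\qquad
\cG=\bigl(\cH\times\Gr(5,F)\bigr)/\PGL(F).
\end{gather*}
All three actions are generically free, because the stabilizers on $\cH$ are finite and $\PGL(F)$ acts faithfully on the second factor. Thus $\cT$, $\cB$, $\cG$ are irreducible of dimensions $21$, $7$, $11$ respectively.

\section{Construction of Prym curves of genus eight}\label{sec:constr}

In this section we prove the first assertion of Theorem \ref{thm:model}. Fix $(E,\cF)$ as in the introduction. By Lemma \ref{lem:klein} we may regard $\PP^6=\PP(V^*)$ as a linear subspace of $\PP^{20}=\PP(\wedge^2F^*)$.

Let $\beta\in\wedge^2F^*$ have rank $6$, let $s\in F$ span its kernel, and let $T=s^\perp\subset F^*$. Then $\beta$ is a non--degenerate element of $\wedge^2T$, and under an identification $\wedge^6F^*\cong F$ given by a volume form, $\beta^3$ corresponds to a non--zero multiple of $s$. Choose $e\in F^*$ with $e(s)=1$. Any $\Phi\in\wedge^2F^*$ is uniquely written as
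\[
\Phi=e\wedge\ell+B,\qquad \ell=\Phi(s,\cdot)\in T,\quad B\in\wedge^2T .
\]
Define a scalar $Q$ and a skew form $A$ on $T$ by
\[
B^2\wedge\beta=Q\,\beta^3,\qquad t\wedge t'\wedge B\wedge\beta=A(t,t')\,\beta^3\quad(t,t'\in T).
\]
They are respectively quadratic and linear in $\Phi$, and
\begin{equation}\label{eq:expand}
\Phi^2\wedge\beta=2\,e\wedge\ell\wedge B\wedge\beta+Q\,\beta^3 .
\end{equation}
Hence the locus \eqref{eq:locus} is defined by $\ell\wedge B\wedge\beta=0$, that is, by the six quadratic equations $A(\ell,\cdot)=0$.

Multiplication by a non--degenerate element of $\wedge^2T$ is an isomorphism $\wedge^2T\to\wedge^4T$. So the entries of $\ell$ and $A$ are homogeneous coordinates on $\PP^{20}$, and they define a scheme $X$ as in \S\ref{ssec:hu}. We set
\[
D=X\cap\PP^6 .
\]

From now on $\beta$ and $e$ are general. As $\cF$ is globally generated of rank $2$, the section $s$ vanishes nowhere. It follows that $s\wedge F\subset V$ has dimension $6$, so the equations $\ell=0$ define a single point $p\in\PP^6$. We have $s\in\ker\Phi_p$, and therefore $\Phi_p$ has rank $6$ by Lemma \ref{lem:klein}. The locus \eqref{eq:locus} is $D\cup\{p\}$.

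\begin{proposition}\label{prop:constr}
For general $\beta$ the following hold.
\begin{itemize}
\item[(i)] The scheme $D$ is an arithmetically Cohen--Macaulay curve of degree $21$, not containing $p$, with $\omega_D\cong\cO_D(2)$. The six quadrics $A(\ell,\cdot)$ form a basis of $H^0(\cI_D(2))$.
\item[(ii)] One has $D=C\cup E$, where $C$ is a smooth irreducible curve of genus $8$ and degree $14$, meeting $E$ transversally in a set $Z$ of $14$ points.
\item[(iii)] The line bundle $\eta=\cO_C(1)(-Z)$ has order two, and $C\subset\PP^6$ is the Prym--canonical model of $(C,\eta)$.
\end{itemize}
\end{proposition}

\begin{proof}
We have $E\subset D$, since $\Phi^2=0$ along $E$ and $p\notin E$. We first study $D$ away from $E$.

\begin{claim}\label{cl:off}
The point $p$ is not in $D$. The scheme $D\setminus E$ is empty or smooth of pure dimension one, and $\Phi$ has rank $6$ at all of its points.
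\end{claim}

\begin{proof}[Proof of Claim \ref{cl:off}]
Suppose that $[v]\in D$ and $\Phi_v$ has rank $4$. By Lemma \ref{lem:klein} its kernel is $K=H^0(\cF(-\Delta))$, with $\deg\Delta=2$. The form $\Phi_v^2$ generates $\wedge^4K^\perp$, so $\Phi_v^2\wedge\beta$ corresponds to a vector of $K$, which is zero if and only if $\beta|_K=0$. This vector is a multiple of $s$, and $s\notin K$, whence $\beta|_K=0$. These are three linear conditions on $\beta$, whereas $\Delta$ depends on two parameters. So this does not occur for general $\beta$, and $D\setminus E$ lies in the open set $\Omega\subset\PP^{20}$ of forms of rank $6$.

The group $\GL(F)$ acts transitively on $\Omega$, and $X$ is a general translate of a fixed subscheme of $\PP^{20}$. We may thus apply Kleiman's transversality theorem \cite{Kl} on $\Omega$. By \S\ref{ssec:hu}, the set $X\cap\{\ell=0\}$ has codimension $7$ in $\PP^{20}$, so it misses $\PP^6\cap\Omega$, and $p\notin D$. The rest of $X$ is smooth of codimension $5$, so it meets $\PP^6\cap\Omega$ in a smooth, possibly empty, curve.
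\end{proof}

Thus $D$ is the zero scheme of a regular section of the bundle $\cN(2)$ on $\PP^6\setminus\{p\}$, where $\cN\subset T^*\otimes\cO$ is as in \eqref{eq:N}. In particular it does not depend on $e$. Since $\det\cN(2)=\cO(9)$, adjunction gives $\omega_D\cong\cO_D(2)$. Differentiating the section along $E$ we get a map of bundles of rank $5$,
\[
\delta:N_{E/\PP^6}\longrightarrow\cN(2)|_E .
\]

\begin{claim}\label{cl:on}
The determinant of $\delta$ is not identically zero, and its zeros are simple.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:on}]
Let $\cK$ be the kernel of $F\otimes\cO_E\to\cF$. Its fibre at $x\in E$ is $K=H^0(\cF(-x))=\ker\Phi_x$, of dimension $5$. Up to one--dimensional factors, the normal space to $E$ at $x$ is $V'^*$, where $V'=H^0(\det\cF\otimes\cO_E(-2x))$. If $v\in V^*$ has image $n\in V'^*$, then $\Phi_v|_K$ is the skew form $\Phi'_n$ attached in \S\ref{ssec:klein} to the stable bundle $\cF(-x)$, which has degree $5$.

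The differential of $\Phi^2\wedge\beta$ at $x$ sends $v$ to $2\,\Phi_x\wedge\Phi_v\wedge\beta$. Since $\Phi_x$ generates $\wedge^2K^\perp$, this form corresponds to a vector of $K$, which is identified with $\Phi'_n\wedge\beta|_K\in\wedge^4K^*$. As $s\notin K$, the projection $F\to F/\langle s\rangle=T^*$ maps $K$ isomorphically onto the fibre of $\cN$ at $x$. By \eqref{eq:expand}, these identifications, which are algebraic in $x$, turn $\delta$ into the map
\[
\delta_b:V'^*\longrightarrow\wedge^4K^*,\qquad n\longmapsto\Phi'_n\wedge b,\qquad\text{with } b=\beta|_K .
\]

Let now $b$ vary in the $10$--dimensional space $\wedge^2K^*$. Call $b$ \emph{special} if $\rk b\leq2$, or if $\ker\delta_b$ contains some $n$ with $\rk\Phi'_n=2$. The forms of rank at most $2$ fill a cone of dimension $7$. By Lemma \ref{lem:klein} the points $[n]$ with $\rk\Phi'_n=2$ form a curve, and for each of them $\Phi'_n\wedge b=0$ amounts to three linear conditions on $b$. So the special forms are a closed subset of codimension at least $2$.

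Assume that $b$ is not special and $\det\delta_b=0$. Then $b$ has rank $4$; let $k$ span its kernel. If $\Phi'_n\wedge b=0$, contraction with $k$ gives $\Phi'_n(k,\cdot)\wedge b=0$, whence $\Phi'_n(k,\cdot)=0$. Thus $\ker\delta_b$ is a space of skew forms on the $4$--dimensional space $K/\langle k\rangle$, all of whose non--zero members are non--degenerate. Such a space has dimension at most one, since the Pfaffian has a zero on every pencil. Let $n$ span $\ker\delta_b$, and let $\xi\in K^*$ span the annihilator of the image of $\delta_b$ for the wedge product. The derivative of $\det\delta_b$ in the direction $b'$ is then a fixed non--zero multiple of $\xi\wedge\Phi'_n\wedge b'$. As $\Phi'_n$ has rank $4$, we have $\xi\wedge\Phi'_n\neq0$, so this derivative is non--zero for some $b'$.

We conclude that, in the total space of $\wedge^2\cK^*$ and outside a closed subset of codimension at least $2$, the equation $\det\delta_b=0$ defines a smooth divisor. The evaluation map $E\times\wedge^2F^*\to\wedge^2\cK^*$ is smooth and surjective. Hence the inverse image of that closed subset does not dominate $\wedge^2F^*$, and by generic smoothness the inverse image of the divisor has finite and reduced general fibre over $\wedge^2F^*$. This proves the claim.
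\end{proof}

Where $\delta$ is invertible, $D$ coincides with $E$. At a zero $x$ of $\det\delta$, the map $\delta$ has corank one, because the zero is simple. So, after a change of frame of $\cN$, four of the five local equations of $D$ define a smooth surface containing $E$. On this surface the fifth equation reads $uf=0$, where $u$ is an equation of $E$, and $f|_E$ equals $\det\delta$ up to a unit. Hence $D$ has a node at $x$, with $E$ as one of its branches. Together with Claim \ref{cl:off}, this shows that $D=C\cup E$, with $C$ smooth and meeting $E$ transversally in a finite set $Z$. From $\omega_D\cong\cO_D(2)$ we get
\begin{equation}\label{eq:adj}
\cO_E(Z)\cong\cO_E(2),\qquad\omega_C(Z)\cong\cO_C(2).
\end{equation}
In particular $Z$ consists of $14$ points.

Since $D$ is a linear section of $X$ of the expected dimension, Theorem \ref{thm:hu} shows that $D$ is arithmetically Cohen--Macaulay, with homogeneous ideal generated by the six quadrics $A(\ell,\cdot)$ and the cubic $\Pf(A)$. As $p\notin D$, the form $A$ is non--degenerate at $p$, so the six quadrics have independent differentials at $p$ and are linearly independent. Therefore
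\[
h^0(\cO_D)=1,\qquad H^0(\cO_D(1))=V,\qquad h^0(\omega_D)=h^0(\cO_D(2))=28-6=22 .
\]
So $D$ has arithmetic genus $22$, and $2\deg D=\deg\omega_D=42$. This proves (i), and gives $\deg C=14$.

Consider the exact sequence $0\to\omega_C\to\omega_D\to\cO_E(2)\to0$. It is exact on global sections, because $E$ is projectively normal, and $H^1(\cO_E(2))=0$. Hence $h^0(\omega_C)=22-14=8$ and $h^1(\omega_C)=h^1(\omega_D)=1$. Thus $C$ is connected of genus $8$, which proves (ii).

The key to (iii) is the following:

\begin{claim}\label{cl:Q}
The quadric $Q$ cuts out on $C$ the divisor $2Z$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:Q}]
We work locally on $C$, where $\ell$ does not vanish. Complete $\ell$ to a symplectic frame of $T\otimes\cO_C$, so that
\[
T\otimes\cO_C=\langle\ell,m\rangle\oplus T_1,\qquad\beta=\ell\wedge m+\beta_1,
\]
with $T_1$ of rank $4$ and $\beta_1\in\wedge^2T_1$ non--degenerate. Write
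\[
B=\ell\wedge t+m\wedge t_1+B_1,\qquad t\in\langle m\rangle\oplus T_1,\quad t_1\in T_1,\quad B_1\in\wedge^2T_1 .
\]
The equation $\ell\wedge B\wedge\beta=0$, which holds along $C$, becomes $t_1\wedge\beta_1=0$ and $B_1\wedge\beta_1=0$. The former forces $t_1=0$. Using the latter, we find
\begin{equation}\label{eq:local}
\Phi=(e-t)\wedge\ell+B_1,\qquad Q\,\beta^3=B^2\wedge\beta=\ell\wedge m\wedge B_1^2 .
\end{equation}
So $\rk\Phi=2+\rk B_1$, and $Q$ equals $\Pf(B_1)$ up to a unit. On $C\setminus Z$ the rank of $\Phi$ is $6$, hence $Q\neq0$. At a point of $Z$ the rank of $\Phi$ is $2$, hence all entries of $B_1$ vanish, and $Q$ vanishes to order at least $2$. As $\deg\cO_C(2)=28=\deg(2Z)$, the claim follows.
\end{proof}

By Claim \ref{cl:Q} we have $\eta^{\otimes2}\cong\cO_C$, and then $\omega_C\otimes\eta\cong\cO_C(3)(-2Z)\cong\cO_C(1)$ by \eqref{eq:adj}. The space $H^0(\eta)$ is the kernel of the restriction map $V=H^0(\cO_D(1))\to H^0(\cO_E(1))$, which is zero; so $\eta$ is not trivial. Similarly, the kernel of $V\to H^0(\cO_C(1))$ is $H^0(\cO_E(1)(-Z))=0$. Since $h^0(\omega_C\otimes\eta)=7$, the curve $C$ is embedded by the complete linear system $|\omega_C\otimes\eta|$. This ends the proof of the proposition.
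\end{proof}

\section{A birational model of $\cR_8$}\label{sec:bir}

Over a dense open subset of $\cH\times\PP(\wedge^2F^*)$, the curves $C$ and the divisors $Z$ of Proposition \ref{prop:constr} form smooth families. We thus obtain a $\PGL(F)$--invariant rational map to $\cR_8$, that is, a rational map
\[
\alpha:\cT\dashrightarrow\cR_8,\qquad(E,\cF,[\beta])\longmapsto(C,\eta).
\]
In order to invert it, we look at the \emph{linear syzygies} of $C$, by which we mean the elements of the kernel of the multiplication map $V\otimes H^0(\cI_C(2))\to H^0(\cI_C(3))$. Let $t_1,\ldots,t_6$ be a basis of $T$ and write $\ell=\sum\ell_it_i$, so that $\ell_1,\ldots,\ell_6\in V$ are independent equations of $p$. Since $A(\ell,\ell)=0$, the tensor
\[
\gamma_\beta=\sum_{i=1}^6\ell_i\otimes A(\ell,t_i)
\]
is a non--zero linear syzygy of $C$.

\begin{lemma}\label{lem:syz}
In the situation of Proposition \ref{prop:constr}, every linear syzygy of $C$ is a multiple of $\gamma_\beta$.
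\end{lemma}

\begin{proof}
The kernel of $H^0(\cO_D(2))\to H^0(\cO_C(2))$ is $H^0(\cO_E(2)(-Z))$, which has dimension one by \eqref{eq:adj}. So $H^0(\cI_C(2))$ is spanned by $H^0(\cI_D(2))$ and by one further quadric $Q'$, which does not contain $E$. Restricting a linear syzygy to $E$, which is irreducible and spans $\PP^6$, we see that the coefficient of $Q'$ is zero. The syzygy therefore reads $A(\ell,\lambda)=0$ for some $\lambda\in T\otimes V$.

Since $D$ is the zero scheme of a regular section of $\cN(2)$, we have
\[
(\cI_D/\cI_D^2)(2)\cong\cN^*|_D=(T\otimes\cO_D)/\ell\cdot\cO_D(-1),
\]
and for $t\in T$ the class of the quadric $A(\ell,t)$ corresponds to the class of $t$. Hence $\lambda|_D=c\,\ell|_D$ for some $c\in H^0(\cO_D)=\CC$. As $D$ lies in no hyperplane, $\lambda=c\,\ell$.
\end{proof}

The proof of Theorem \ref{thm:model} is completed by the following:

\begin{proposition}\label{prop:bir}
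The map $\alpha:\cT\dashrightarrow\cR_8$ is birational.
\end{proposition}

\begin{proof}
Both varieties are irreducible of dimension $21$, so it suffices to prove that $\alpha$ is generically injective. Let $(E,\cF,[\beta])$ and $(E',\cF',[\beta'])$ be general in the sense of \S\ref{sec:constr}, and assume that they give isomorphic Prym curves. The isomorphism is induced by a projectivity between the Prym--canonical models $C$ and $C'$, which by Lemma \ref{lem:syz} carries $\gamma_\beta$ to a multiple of $\gamma_{\beta'}$.

The tensor $\gamma_\beta$ has rank $6$, so it determines the span of the linear forms $\ell_i$ and the span of the quadrics $A(\ell,t_i)$. These define $\{p\}$ and $C\cup E\cup\{p\}$ respectively. Hence the projectivity maps $p$ to $p'$ and $E$ to $E'$. Since $\cF$ is determined by $\cO_E(1)$, we may assume that $(E,\cF)=(E',\cF')$ and that the projectivity is the identity.

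The kernels of $\beta$ and $\beta'$ both coincide with the kernel of $\Phi_p$. So we may use the same $s$, $T$, $e$, $\ell$ and $B$ for the two forms. The proportionality of $\gamma_\beta$ and $\gamma_{\beta'}$ now means that, for some $c\in\CC^*$, the form $\ell\wedge B\wedge(\beta'-c\beta)$ vanishes identically on $V^*$. We differentiate at $p$, where $\ell=0$ and $B=\Phi_p$. Since $\ell:V^*\to T$ is surjective, we get $\Phi_p\wedge(\beta'-c\beta)=0$. As $\Phi_p$ is a non--degenerate element of $\wedge^2T$, it follows that $\beta'=c\beta$.
\end{proof}

\section{Rationality of $\cR_8$}\label{sec:rat}

In this section we prove Theorem \ref{thm:main}. We begin by trading the skew form $\beta$ for a $5$--dimensional space of sections of $\cF$.

\begin{lemma}\label{lem:trade}
One has $\cT\approx\cB\times\PP^{14}\approx\cG\times\PP^{10}$.
\end{lemma}

\begin{proof}
The map $[\beta]\mapsto\ker\beta$ identifies $\PP(\wedge^2F^*)$ birationally with the projectivization of the vector bundle on $\PP(F)$ whose fibre at $[s]$ is $\wedge^2(s^\perp)\otimes\langle s\rangle^{\otimes2}$. This bundle has rank $15$ and scalars act trivially on it, so it is $\PGL(F)$--linearized. Hence $\cT\approx\cB\times\PP^{14}$ by Lemma \ref{lem:noname}.

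Scalars also act trivially on the bundle on $\PP(F)$ with fibre $F\otimes\langle s\rangle^*$ at $[s]$, and on the bundle on $\Gr(5,F)$ with fibre $F\otimes(\det U)^*\otimes\det(F/U)^{\otimes2}$ at $U$. Applying Lemma \ref{lem:noname} to these two bundles we find
\[
\cB\times\Gr(5,7)\approx\bigl(\cH\times\PP(F)\times\Gr(5,F)\bigr)/\PGL(F)\approx\cG\times\PP^6 .
\]
Thus $\cB\times\PP^{10}\approx\cG\times\PP^6$, and it remains to multiply by $\PP^4$.
\end{proof}

The space $\cG$ parametrizes triples $(E,\cF,U)$ with $U\subset H^0(\cF)$ of dimension $5$. We will describe it by means of the quintic del Pezzo threefold, about which we recall a few facts.

Let $U$ be a vector space of dimension $5$. The smooth three--dimensional linear sections $Y=\Gr(2,U^*)\cap\PP^6$ are all equivalent under $\PGL(U)$. The stabilizer of $Y$ is $\PGL_2$, acting on $U$ as on $\Sym^4\CC^2$ (cf.\ \cite{MU}, \cite[\S5.1]{KPS}), and $\omega_Y\cong\cO_Y(-2)$. Let $\cU$ and $\cQ$ be the tautological subbundle and quotient bundle on $Y$, of ranks $2$ and $3$. By \cite[\S2.3]{LP}, they are simple, $W=\Hom(\cU,\cQ^*)$ has dimension $3$, and
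\begin{equation}\label{eq:van}
\Hom(\cQ^*,\cU)=\Ext^1(\cQ^*,\cU)=0,\qquad h^0(\cU(1))=5,\qquad h^1(\cU(1))=0 .
\end{equation}
Furthermore $\cQ^*(1)\cong\wedge^2\cQ$, and Bott's theorem together with the Koszul complex of $Y$ gives an isomorphism of $\PGL_2$--modules
\begin{equation}\label{eq:Lambda}
\Lambda:=H^0(\cQ^*(1))\cong\wedge^2U^*\cong\Sym^6\CC^2\oplus\Sym^2\CC^2 .
\end{equation}
A vector bundle $\cE$ on $Y$ is called \emph{Ulrich} if $\cE(-j)$ has no cohomology for $j=1,2,3$.

\begin{thm}[{\cite[Prop.~3.4]{LP}}, see also \cite{Fa}]\label{thm:lp}
Every Ulrich bundle $\cE$ of rank $2$ on $Y$ has a resolution
\[
0\longrightarrow\cU^{\oplus2}\longrightarrow(\cQ^*)^{\oplus2}\longrightarrow\cE(-1)\longrightarrow0 .
\]
\end{thm}

Fix two vector spaces $H_1,H_2$ of dimension $2$, and set
\begin{gather*}
P=\Hom(H_1\otimes\cU,H_2\otimes\cQ^*)=\Hom(H_1,H_2\otimes W),\\
\Gamma=\GL(H_1)\times\GL(H_2)\times\PGL_2 .
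\end{gather*}
Let $P^\circ\subset P$ be the open set of maps $a$ which are injective on every fibre, and let $\cE_a(-1)$ be the cokernel of $a$. By \eqref{eq:van}, the spaces
\begin{equation}\label{eq:V}
H^0(\cE_a)=(H_2\otimes\Lambda)\big/a\bigl(H_1\otimes H^0(\cU(1))\bigr)
\end{equation}
are the fibres of a $\Gamma$--linearized vector bundle $\cV$ of rank $10$ on $P^\circ$.

\begin{proposition}\label{prop:G}
The group $\Gamma$ acts generically freely on the total space of $\cV$, and $\cV/\Gamma\approx\cG$.
\end{proposition}

\begin{proof}
Let $\cV^\circ$ be the open set of pairs $(a,\sigma)\in\cV$ such that the zero scheme of $\sigma$ is a smooth connected curve $E$ of genus one and degree $7$, spanning $\PP^6$, on which $\cF=\cU^*|_E$ is stable. For such a pair the map $U\to H^0(\cF)$ is injective: if $u\neq0$ were in its kernel, the $4$--dimensional space $u\wedge U$ of linear forms on $\PP(\wedge^2U^*)=\PP^9$ would vanish on $E$. We thus have a $\Gamma$--invariant assignment
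\[
\pi:(a,\sigma)\longmapsto(E,\cF,U).
\]

\begin{claim}\label{cl:dom}
The general triple in $\cG$ is in the image of $\pi$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:dom}]
Fix $(E,\cF)$. If $f,f'\in F$ are independent and $f\wedge f'=0$ in $V$, then $f$ and $f'$ are sections of a line subbundle $N\subset\cF$, whose degree $d$ is $2$ or $3$ by stability. Since $\dim\Hom(N,\cF)=7-2d$, the pencils $\langle f,f'\rangle$ of this kind depend on at most
\[
1+(6-2d)+2(d-2)=3
\]
parameters. Containing a given pencil imposes four conditions on $U\in\Gr(5,F)$. Hence, for general $U$, the kernel of $\wedge^2U\to V$ contains no non--zero decomposable vector. As $\Gr(2,U)$ has codimension $3$ in $\PP^9$, this kernel has dimension at most $3$, so $\wedge^2U\to V$ is surjective.

It follows that $U$ generates $\cF$ and embeds $E$ in $\Gr(2,U^*)$ as an elliptic normal curve spanning a $\PP^6$. The hyperplanes tangent to $\Gr(2,U^*)$ are those defined by decomposable vectors, so none of them contains this $\PP^6$. Therefore $\Gr(2,U^*)\cap\PP^6$ is a smooth threefold, which we may identify with $Y$.

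We now apply the Serre construction, as in \cite[Prop.~6.1]{Be}. We have $\det N_{E/Y}\cong\cO_E(2)$, and by duality
\begin{equation}\label{eq:ext}
\Ext^1(\cI_{E/Y}(2),\cO_Y)\cong H^2(\cI_{E/Y})^*\cong H^1(\cO_E)^*\cong\CC .
\end{equation}
The non--split extension
\begin{equation}\label{eq:serre}
0\longrightarrow\cO_Y\stackrel{\sigma}{\longrightarrow}\cE\longrightarrow\cI_{E/Y}(2)\longrightarrow0
\end{equation}
is a vector bundle with a section $\sigma$ whose zero scheme is $E$. The sheaves $\cO_Y(-1)$ and $\cI_{E/Y}(1)$ have no cohomology, so the same holds for $\cE(-1)$ and, by duality, for $\cE(-3)$. It holds for $\cE(-2)$ too, because the coboundary map $H^2(\cI_{E/Y})\to H^3(\omega_Y)$ is bijective. Thus $\cE$ is Ulrich, and $\cE\cong\cE_a$ for some $a\in P^\circ$ by Theorem \ref{thm:lp}.
\end{proof}

In particular $\cV^\circ$ is not empty, and $\pi$ is a dominant rational map from the irreducible variety $\cV$ to $\cG$. We check that it separates orbits. Suppose that $(a,\sigma)$ and $(a',\sigma')$ give isomorphic triples. The isomorphism yields an element of $\PGL(U)$ that maps $E$ to $E'$. It preserves their common span $\PP^6$, hence it preserves $Y$ and lies in $\PGL_2$. So we may assume $E=E'$. The Koszul complexes of $\sigma$ and $\sigma'$ are non--split extensions as in \eqref{eq:serre}, so by \eqref{eq:ext} there is an isomorphism $\cE_a\to\cE_{a'}$ sending $\sigma$ to $\sigma'$. By \eqref{eq:van}, and since $\cU$ and $\cQ$ are simple, it lifts to a unique element of $\GL(H_1)\times\GL(H_2)$. This proves $\cV/\Gamma\approx\cG$.

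Finally, let $(g_1,g_2,h)\in\Gamma$ fix a general $(a,\sigma)$. Then $h$ induces an automorphism of a general triple $(E,\cF,U)$, so $h=1$ by \S\ref{ssec:quot}. Now $(g_1,g_2)$ induces an automorphism $\psi$ of $\cE_a$ fixing $\sigma$. On $\cI_{E/Y}(2)$ it acts by a scalar, which equals $1$ because \eqref{eq:serre} does not split. Hence $\psi-\mathrm{id}$ comes from $\Hom(\cI_{E/Y}(2),\cO_Y)=0$. By the uniqueness of the lift, $g_1$ and $g_2$ are the identity.
\end{proof}

\begin{lemma}\label{lem:free}
The group $\PGL_2$ acts generically freely on $\Gr(2,\Lambda)$, and the variety $\bigl(\Gr(2,\Lambda)/\PGL_2\bigr)\times\Aff^6$ is rational.
\end{lemma}

\begin{proof}
By \eqref{eq:Lambda}, the weights of a maximal torus of $\PGL_2$ on $\Lambda$ are $0,\pm1$, each with multiplicity two, and $\pm2,\pm3$, each with multiplicity one. So the non--trivial elements of this torus have altogether finitely many eigenspaces, all of dimension at most $6$. As maximal tori depend on two parameters, the fixed points in $\PP(\Lambda)=\PP^9$ of non--trivial semisimple elements fill a set of dimension at most $7$. The unipotent subgroups depend on one parameter, and the fixed locus of each of their non--trivial elements is a line depending only on the subgroup. Hence a general line in $\PP^9$ contains no fixed point of any non--trivial element. Since an element preserving a line has a fixed point on it, the first assertion follows.

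The group $\PGL_2\cong\SO_3$ also acts generically freely on $\CC^3\oplus\CC^3$, and the three scalar products of a pair of vectors identify the quotient with $\Aff^3$. Applying Lemma \ref{lem:noname} to the two projections of $\Gr(2,\Lambda)\times(\CC^3\oplus\CC^3)$, we get
\[
\bigl(\Gr(2,\Lambda)/\PGL_2\bigr)\times\Aff^6\approx\Aff^3\times\Gr(2,10).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the representation $S=P\oplus(H_2\otimes\Lambda)$ of $\Gamma$. Over $P^\circ$ it maps onto $\cV$ by \eqref{eq:V}, and the fibres are affine spaces of dimension $10$. More precisely, $P^\circ\times(H_2\otimes\Lambda)$ is an open subset of the projectivization of the $\Gamma$--linearized bundle of rank $11$ on $\cV$ whose fibre at $(a,\sigma)$ consists of the pairs $(r,c)\in(H_2\otimes\Lambda)\oplus\CC$ such that $r$ maps to $c\sigma$. By Lemma \ref{lem:noname}, Proposition \ref{prop:G}, Lemma \ref{lem:trade} and Proposition \ref{prop:bir} we therefore have
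\[
S/\Gamma\approx\cG\times\PP^{10}\approx\cT\approx\cR_8 .
\]

We compute $S/\Gamma$ in another way. The factor $\GL(H_1)$ acts only on $P=\Hom(H_1,H_2\otimes W)$, with quotient $\Gr(2,H_2\otimes W)$. By Lemma \ref{lem:free}, the remaining group $\GL(H_2)\times\PGL_2$ acts generically freely on $H_2\otimes\Lambda$, with quotient $\Gr(2,\Lambda)/\PGL_2$. Lemma \ref{lem:noname}, applied to the bundle on $H_2\otimes\Lambda$ with constant fibre $H_2\otimes W$, gives
\[
S/\Gamma\approx\bigl(\Gr(2,\Lambda)/\PGL_2\bigr)\times\Gr(2,6).
\]
Since $\Gr(2,6)$ is rational of dimension $8\geq6$, this variety is rational by Lemma \ref{lem:free}.
\end{proof}

\section{Proof of Corollary \ref{cor:more} and some remarks}\label{sec:last}

\begin{proof}[Proof of Corollary \ref{cor:more}]
The Prym map $\cR_g\to\cA_{g-1}$ is birational onto its image for $g\geq7$ by \cite{FS}, so the first assertion follows from Theorem \ref{thm:main}.

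For the second one, consider the variety $I$ of quadruples $(E,[s],[v],[\beta])$, where $(E,[s])\in\cH\times\PP(F)$, the point $[v]$ lies in the span of $E$, the form $\Phi_v$ has rank $6$ and $\ell=\Phi_v(s,\cdot)\neq0$, and $\beta\in\wedge^2(s^\perp)$ satisfies $\ell\wedge B\wedge\beta=0$. The last condition says that $\overline B\wedge\overline\beta=0$, where the bars denote the images in $\wedge^2(T/\langle\ell\rangle)$. Since $\overline B$ has rank $4$, multiplication by $\overline B$ maps onto $\wedge^4(T/\langle\ell\rangle)$, so we have five independent linear conditions on $\beta$. Thus $I$ is a $\PP^9$--bundle over an open subset of a $\PP^6$--bundle over $\cH\times\PP(F)$. Both are projectivizations of subbundles of $\wedge^2F^*\otimes\langle s\rangle^{\otimes2}$, which is $\PGL(F)$--linearized.

By Claim \ref{cl:off} and Proposition \ref{prop:constr}, the fibre of $I$ over a general pair $(E,[\beta])$ is $C\setminus Z$. So $I/\PGL(F)\approx\cR_{8,1}$ by Proposition \ref{prop:bir}, and Lemmas \ref{lem:noname} and \ref{lem:trade} give
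\[
\cR_{8,1}\approx\cB\times\PP^6\times\PP^9\approx\cR_8\times\PP^1 .\qedhere
\]
\end{proof}

\begin{remark}\label{rem:cover}
The \'etale double cover of $C$ defined by $\eta$ can be seen in $\PP(\wedge^2F^*)$. With the notation of \eqref{eq:local}, at a point of $C$ the form $\Phi+\tau\beta$ has rank at most $4$ if and only if
\[
(B_1+\tau\beta_1)^2=B_1^2+\tau^2\beta_1^2=0,
\]
that is, $\tau^2+3Q=0$. Hence the line joining $[\beta]$ to a point $[\Phi]$ of $C\setminus Z$ meets the Pfaffian variety of forms of rank at most $4$ in two points $[\Phi\pm\tau\beta]$. By Claim \ref{cl:Q}, the double cover is the normalization of the curve swept out by these points.
\end{remark}

\begin{remark}\label{rem:pg}
By Lemma \ref{lem:syz} and Proposition \ref{prop:bir}, the general Prym--canonical curve of genus $8$ has, up to scalars, exactly one linear syzygy, and this syzygy has rank $6$. We thus recover the failure of the Prym--Green conjecture in genus $8$ established in \cite{CFVV}, and $\gamma_\beta$ is an explicit formula for the syzygy responsible for it.
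\end{remark}

\begin{remark}\label{rem:j}
The $j$--invariant of $E$ defines a dominant rational map $\cR_8\dashrightarrow\Aff^1$. By Theorem \ref{thm:model}, its general fibre is birational to the quotient of $\PP^{20}=\PP(\wedge^2F^*)$ by the group of automorphisms of $E$ preserving $\det\cF$. This group is an extension of $\mathbb Z/2$ by $(\mathbb Z/7)^2$, of order $98$.
\end{remark}

\end{document}
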